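\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extremality of Random Regular Graphs]{Extremality of Random Regular Graphs for Bisections and Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, up to superexponentially rare exceptions, the random $d$-regular graph is the worst instance of every local optimization problem. For example, for every $C$, all but an $e^{-Cn}$ fraction of $d$-regular graphs have bisection width at most, and independence number at least, the typical value, up to $o(n)$. The same constants are valid whenever half-edges are matched at random within large blocks, as in a random lift of an arbitrary regular graph. For spin glasses, no choice of signs is asymptotically more frustrated than a random one. We assume no convexity. As a by-product, the minimum bisection ratio of random regular graphs converges.
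\end{abstract}

\maketitle

\section{Introduction}

The interpolation method of Guerra and Toninelli \cite{GT} compares a random system with a disjoint union of smaller ones. Bayati, Gamarnik, and Tetali \cite{BGT} used it to show that the independence ratio and maximum cut ratio of sparse random graphs converge. Gamarnik \cite{Gam} and Salez \cite{Sal} isolated the convexity that the comparison needs. Huang \cite{Hua} extended the method to maximum bisections, including those of graphs with random signs that are positive with probability $p\ge\frac12$, and left the minimum bisection open. Building on this, Aronow and Lopatto \cite{AL} showed that maximum cut and maximum bisection have the same limit on random regular graphs. The large-degree asymptotics of extremal cuts are due to Dembo, Montanari, and Sen \cite{DMS}.

These results attach constants to the random regular graph. We ask how far those constants govern other regular graphs. A solution found by a local algorithm exists on every regular graph of large girth, but local algorithms are not optimal in general. For independent sets they lose a factor of two at large degree \cite{RV}, and they are suboptimal for every $d\ge18$ \cite{CH}. Other models, such as random lifts \cite{ALM}, have therefore been treated one problem at a time.

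In this paper we prove a general comparison. Split the half-edges into large blocks in any way, and match them at random blockwise. We show that the optimum of every local problem, and the free energy of every spin system with positive weights, is then at least its value on the random regular graph. The probability of failure is smaller than every exponential in $n$. Martingale concentration gives only a fixed exponential rate. The stronger bound survives a union bound over all signings of the edges, so it also covers disorder chosen by an adversary who sees the graph.

Superexponential lower tails are known for the Sherrington--Kirkpatrick model without external field \cite{Tal}. Parisi and Rizzo \cite{PR} argued heuristically that the $\pm1$ spin glass on regular graphs shares the anomalous fluctuations of that model. Castellana and Zdeborov\'a \cite{CZ} studied adversarial signs by the cavity method. A comparison with the best subsequence also proves that limits exist. This answers Huang's question for regular graphs, and gives the local-global convergence conjectured by Hatami, Lov\'asz, and Szegedy \cite{HLS}.

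The key idea is to follow many independent solutions at once. We show that the property of having the maximal number of such tuples survives the deletion of an \emph{arbitrary} set of edges, followed by a random rematching. We then show that boundedly many of these operations bring a random graph close to any given event of probability $e^{-O(n)}$.

Several ingredients come from earlier work. The first moment exponent is that of Bowen \cite{Bow} and Bordenave and Caputo \cite{BC}; see Shriver \cite{Shr} for block models. Backhausz, Bordenave, and Szegedy \cite{BBS} combine second moments with concentration to realize processes on random regular graphs. Entropy relative to a random past goes back to Kieffer \cite{Kie}, and is used on trees in \cite{AP}. Our choice of past is suggested by spatial coupling \cite{KRU}, and the repeated sampling in Section~\ref{sec-prop} is in the spirit of \cite{ALWZ}.

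\section{Preliminaries}

\subsection{Block Models}

Fix $d\ge3$, and let $dn$ be even. A \emph{graph} is a perfect matching of the set $[n]\times[d]$ of half-edges, regarded as a $d$-regular multigraph on $[n]$.

A \emph{block model} is a partition of the half-edges into blocks, together with an involution $\beta\mapsto\bar\beta$ on the blocks. We identify it with the set $\Omega$ of graphs that match each $\beta$ into $\bar\beta$. We assume that $\Omega$ is nonempty and give it the uniform measure.

With one block we get the configuration model $\GG_{n,d}$. It is simple with probability bounded away from zero, and is then a uniform simple $d$-regular graph \cite{Wor}. Random bipartite regular graphs need two blocks. A random $k$-lift of any $d$-regular graph on $n/k$ vertices needs $dn/k$ blocks. More generally, one may divide the edges of any $d$-regular graph into groups of size $k$, and rematch the half-edges in each group.

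Suppose that $Y$ changes by at most $K$ when two edges are switched. Exposing the edges in turn and applying Azuma's inequality, as in \cite{Wor}, gives
\begin{equation}\label{eq-azuma}
\PP(|Y-\EE Y|\ge t)\le2\exp\big(-t^2/(K^2dn)\big)
\end{equation}
in every block model. The same bound holds for a uniform completion in $\Omega$ of a partial matching $F$. We write $\EE[\,\cdot\mid F]$ for the average over these completions. The abbreviation w.h.p.\ means with probability $1-o(1)$.

\subsection{Graph Parameters}

Fix a set of colors $[q]$ and a group $\Gamma$ of permutations of $[q]$. A \emph{twist} $\gamma$ assigns an element $\gamma_a\in\Gamma$ to each half-edge $a$. Across an edge $ab$, a color $c$ at the vertex of $b$ is \emph{seen} from the vertex of $a$ as $\gamma_a^{-1}\gamma_bc$. Twists encode the signs of a spin glass. For problems without signs, $\Gamma$ is trivial.

Let $T$ be the $d$-regular tree, with root $o$ and balls $B_R$ about $o$. A \emph{process} $X$ is a random coloring of $T$ whose law is invariant under $\mathrm{Aut}(T)\times\Gamma$. We identify a process with its law. Processes form a compact space in the weak topology. A subscript $R$ denotes the marginal law on $B_R$, and $\|\cdot\|$ denotes total variation.

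Let $\sigma\in[q]^n$. The non-backtracking walks from a vertex $v$ form a tree. Color each walk by the color of its endpoint, as seen from $v$ along the walk. Choose $v$ uniformly, and identify this tree with $T$ by a uniform rooted isomorphism. Let $L(G,\gamma,\sigma)$ be the law of the resulting coloring. Its average $\bar L(G,\gamma,\sigma)$ under $\Gamma$ is a process.

For a continuous real function $\varphi$ on processes, define the \emph{free energy}
\begin{equation}\label{eq-free}
\Phi(G,\gamma)=\frac1n\log\sum_{\sigma\in[q]^n}\exp\big(n\varphi(\bar L(G,\gamma,\sigma))\big).
\end{equation}
This includes every finite-range spin system with positive weights. Changing $m$ edges, or $m$ values of $\gamma$, changes $L_R$ by $O_R(m/n)$. Also, $\varphi$ is a uniform limit of Lipschitz functions of finite marginals. Hence $\Phi$ is exponentially concentrated about its mean when $G$ and $\gamma$ are uniform.

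\section{Results}

\subsection{Graph Bisections}

Let $mB$, $MB$, and $\alpha$ denote the minimum bisection, maximum bisection, and independence number.

\begin{thm}\label{thm-bis}
The ratios $mB/n$, $MB/n$, and $\alpha/n$ of $\GG_{n,d}$ converge almost surely to constants $b_d$, $m_d$, and $\alpha_d$. For all $\eps,C>0$ there is $\kappa>0$ such that, in every block model with at most $\kappa n$ blocks,
\[
mB(G)\le(b_d+\eps)n,\qquad MB(G)\ge(m_d-\eps)n,\qquad\alpha(G)\ge(\alpha_d-\eps)n
\]
with probability at least $1-e^{-Cn}$.
\end{thm}

The existence of $m_d$ and $\alpha_d$ is due to \cite{Hua} and \cite{BGT}. The theorem applies to random $k$-lifts of every $d$-regular graph, once $k$ exceeds a constant that does not depend on that graph.

\subsection{Signed Bisections}

For signs $J\in\{\pm1\}^{E(G)}$, let $MB(G,J)$ be the largest sum of signs over the edges cut by a bisection. Let
\[
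M(G,J)=\max_{\sigma\in\{\pm1\}^n}\sum_{e=uv}J_e\sigma_u\sigma_v .
\]

\begin{thm}\label{thm-sign}
For uniform signs, $M(\GG_{n,d},J)/n$ converges almost surely to a constant $e_d$. For all $\eps,C>0$ there is $\kappa>0$ such that, in every block model with at most $\kappa n$ blocks, with probability at least $1-e^{-Cn}$, \emph{every} signing $J$ satisfies
\[
M(G,J)\ge(e_d-\eps)n,\qquad MB(G,J)\ge\frac12\sum_eJ_e+\frac{e_d-\eps}2\,n .
\]
\end{thm}

Thus a random signing of $\GG_{n,d}$ is asymptotically the most frustrated one. Equivalently, the covering radius of the cut space is $(d/4-e_d/2+o(1))n$, and a random word attains it to this order. Constant signs give $m_d\ge d/4+e_d/2$ and $b_d\le d/4-e_d/2$. The heuristic of Zdeborov\'a and Boettcher \cite{ZB} predicts equality in both; we do not address the reverse inequalities.

\subsection{General Spin Systems}

Both theorems follow from our main result.

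\begin{thm}\label{thm-main}
For all $q$, $\Gamma$, and continuous $\varphi$, there is a constant $\varphi_*$ with the following properties.
\begin{enumerate}
\item For uniform $\gamma$, $\Phi(\GG_{n,d},\gamma)\to\varphi_*$ almost surely and in mean.
\item For all $\eps,C>0$ there is $\kappa>0$ such that, in every block model with at most $\kappa n$ blocks,
\[
\PP\Big(\min_\gamma\Phi(G,\gamma)\le\varphi_*-\eps\Big)\le e^{-Cn}.
\]
\end{enumerate}
Part (2) remains true if the sum in \eqref{eq-free} is restricted to colorings whose color frequencies are within $\eps$ of a $\Gamma$-invariant law.
\end{thm}

\begin{cor}\label{cor}
The following statements hold.
\begin{enumerate}
\item For $G=\GG_{n,d}$, uniform $\gamma$, and every $t>0$, we have $\frac1n\log\EE e^{-tn\Phi}\to-t\varphi_*$.
\item If the law of $G_n$ has relative entropy $O(n)$ with respect to a block model with $o(n)$ blocks, then w.h.p.\ $\min_\gamma\Phi(G_n,\gamma)\ge\varphi_*-o(1)$.
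\item The graphs $\GG_{n,d}$ almost surely converge in the local-global sense of \cite{HLS}.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Theorems~\ref{thm-bis} and~\ref{thm-sign} and Corollary~\ref{cor}]
The free energy of $\lambda\varphi$, divided by $\lambda$, is within $(\log q)/\lambda$ of $\max_\sigma\varphi(\bar L)$. Letting $\lambda\to\infty$ shows that Theorem~\ref{thm-main} also holds for this maximum.

Take $q=2$ and $\Gamma$ trivial, and regard $\sigma$ as a set $S$. Up to $O(1)$, the parameters $MB$ and $-mB$ are the maxima of $\pm e(S,S^c)-d\big||S|-n/2\big|$. Also, $\alpha$ is the maximum of $|S|-e(S)$. This proves Theorem~\ref{thm-bis}.

Next take colors $\pm1$, $\Gamma=\{\pm1\}$, $J_{ab}=\gamma_a\gamma_b$, and $\varphi(X)=\frac d2\EE[X_oX_w]$ for a neighbor $w$ of $o$. For each $J$ we obtain a nearly balanced $\sigma$ of energy at least $(e_d-\eps)n$. Balancing it costs $O(\eps n)$. The weight of its cut is $\frac12\sum_{e=uv}J_e(1-\sigma_u\sigma_v)$, so applying this to $-J$ and decreasing $\eps$ proves Theorem~\ref{thm-sign}.

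Part (1) of the corollary holds because $\Phi$ is bounded and $C$ is arbitrary. Part (2) follows from $Q(\cA)\log(1/\PP(\cA))\le\mathrm{KL}(Q\|\PP)+\log2$. For (3), take $\Gamma$ trivial and $\varphi(X)=-\|X_R-\nu\|$, with $\nu$ in a countable dense set. The distance from each $\nu$ to the set $\{L_R:\sigma\in[q]^n\}$ converges. Hence these sets converge in the Hausdorff metric for all $q$ and $R$. Since the graphs are locally tree-like, this is local-global convergence.
\end{proof}

\begin{rem}
The opposite tail is in general only exponential, since $\GG_{n,d}$ is bipartite with probability $e^{-O(n)}$ for even $n$. The analogue of Theorem~\ref{thm-main}(2) fails for Erd\H os--R\'enyi graphs, whose number of edges deviates at exponential cost. Disjoint unions of cliques show that the lower tail of $\alpha$ can be as large as $e^{-O(n\log n)}$. We do not determine the exact speed.
\end{rem}

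The remaining sections prove Theorem~\ref{thm-main}.

\section{Counting Models of a Process}

\subsection{Two Entropies}

We write $H$ and $I$ for Shannon entropy and mutual information. Fix a neighbor $w$ of $o$. For $R\ge1$, let $E_R$ be the set of vertices within distance $R$ of both $o$ and $w$. Put
\[
f_R(X)=H(X_{B_R})-\tfrac d2H(X_{E_R}).
\]

Give the half-edges of $T$ independent uniform labels $\xi_{uv}\in[0,1]$, independent of all colorings. Define \emph{heights} by $z(o)=0$ and $z(v)-z(u)=\xi_{vu}-\xi_{uv}$. For a random coloring $x$ of a finite subtree $D$, with law $\nu$, and for $y\in D$, put
\[
c(\nu,y)=H\big(x(y)\ \big|\ \xi,\ (x(y'):y'\in D,\ z(y')<z(y))\big).
\]
By the chain rule, $\sum_{y\in D}c(\nu,y)=H(\nu)$. The quantity $c(\nu,y)$ is continuous and concave in $\nu$, and invariant under isomorphisms. It can only increase when $\nu$ is replaced by its marginal on a smaller subtree containing $y$. Put
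\[
h_{R,\delta}(X)=\sup_{\|\nu-X_R\|\le\delta}c(\nu,o),\qquad
h(X)=H\big(X_o\mid\xi,\ (X_y:z(y)<0)\big).
\]
By martingale convergence, $h(X)=\lim_{R\to\infty}\lim_{\delta\to0}h_{R,\delta}(X)$.

Call $\sigma$ an \emph{$(R,\delta)$-model} of $X$ if $\|L(G,\gamma,\sigma)_R-X_R\|\le\delta$. Let $Z_{R,\delta}$ be the number of such models.

\subsection{Frames}

Fix a block model, a twist, and an integer $r\ge1$. Give each vertex a mark from a finite set. The mark always includes the values of $\gamma$ at that vertex. Encode a non-backtracking walk by the indices in $[d]$ of all the half-edges it uses.

The \emph{view} of a half-edge $a=(v,i)$ consists of $i$, together with the codes and end marks of the following walks from $v$: those of length less than $r$, and those of length $r$ that start with $a$. The views of two matched half-edges determine each other by re-rooting.

Given $G$, subdivide the blocks according to the views in $G$. Pair each part of $\beta$ with the part of $\bar\beta$ that has the re-rooted view. The resulting block model contains $G$, and we call it a \emph{frame} of depth $r$. Every graph $G'$ in it has the same views as $G$. Indeed, suppose the marked walks of length at most $j<r$ agree in $G$ and $G'$. Then so do those of length $j+1$ starting with $a$, since they can be read from the view of the $G'$-partner of $a$. Hence the frames partition the original block model.

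Work in a frame of depth at least $R$. Let $B_v$ be the tree of codes of length at most $R$ from $v$. For $a$ at $v$, let $E_a\subset B_v$ be the copy of $E_R$ around $a$. It depends only on the block $\beta(a)$, so we also write $E_\beta$. Re-rooting and applying the twist of the edge gives a bijection $\ell\mapsto\bar\ell$, called \emph{reversal}, from colorings of $E_\beta$ to colorings of $E_{\bar\beta}$.

A \emph{labeling} $x$ consists of a coloring $x_v$ of each $B_v$. Write $x_a$ for the restriction of $x_v$ to $E_a$. We say that $x$ \emph{fits} $G$ if $x_b=\overline{x_a}$ for every edge $ab$. By induction on the length of walks, the labelings that fit $G$ correspond bijectively to the colorings $\sigma\in[q]^n$, with $x_v$ equal to $\sigma$ as seen from $v$. We regard a $k$-tuple of labelings as one labeling with colors in $[q]^k$.

Given laws $\nu_v$ on colorings of $B_v$, choose $v$ uniformly, sample from $\nu_v$, and identify $B_v$ with $B_R$ uniformly at random. Denote the resulting law by $\langle\nu\rangle$. For point masses we write $\langle x\rangle$. If $x$ corresponds to $\sigma$, then $\langle x\rangle=L(G,\gamma,\sigma)_R$.

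Let $\Omega_n$ be frames with $o(n)$ blocks and depths tending to infinity, where $n$ runs through an infinite set. We say that they \emph{support} $X$ if the following holds for every $R$. There are laws $\nu_v$ on colorings of $B_v$, and laws $\pi_\beta$ on colorings of $E_\beta$ with $\pi_{\bar\beta}$ the reversal of $\pi_\beta$, such that
\begin{gather}
\sum_v\sum_{a\text{ at }v}\big\|\nu_v|_{E_a}-\pi_{\beta(a)}\big\|=o(n),\qquad\langle\nu\rangle\to X_R,\label{eq-s1}\\
\sum_vH(\nu_v)-\frac12\sum_\beta|\beta|H(\pi_\beta)\ge nh(X)-o(n).\label{eq-s2}
\end{gather}
The next proposition is the heart of the argument. We will apply it twice.

\begin{prop}\label{prop-key}
If the frames $\Omega_n$ support $X$, then for all $R$ and all $\delta,\eps>0$,
\[
\frac1n\log\PP\big(Z_{R,\delta}<e^{n(h(X)-\eps)}\big)\to-\infty .
\]
\end{prop}

\subsection{Moment Bounds}

\begin{lem}\label{lem-count}
In a block model with $o(n)$ blocks, give the half-edges labels from sets of bounded size, equipped with reversal maps. Suppose the labels fit some completion of a partial matching $F$. Let $m_\beta$ be the number of half-edges of $\beta$ not covered by $F$, and let $p_\beta$ be the empirical law of their labels. Then, uniformly, the labels fit a uniform completion of $F$ with probability
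\[
\exp\Big(-\frac12\sum_\beta m_\beta H(p_\beta)+o(n)\Big).
\]
\end{lem}

\begin{proof}
Two classes of size $m$ can be matched in $m!$ ways, and one class with itself in $(m-1)!!$ ways. In both cases each class contributes $\frac12(m\log m-m)+O(\log(m+1))$ to the logarithm. Apply this to the blocks split by label, then to the blocks themselves, and subtract. By concavity, $\sum_\beta\log(|\beta|+1)=o(n)$.
\end{proof}

\begin{lem}\label{lem-moment}
Fix $j,R,\delta$. Uniformly over frames with $o(n)$ blocks and depth at least $R$,
\[
\EE\big[(Z_{R,\delta})^j\big]\le\exp\big(njh_{R,\delta}(X)+o(n)\big).
\]
\end{lem}

\begin{proof}
We sum the probability of fitting over all $x=(x^1,\dots,x^j)$ with $\|\langle x^i\rangle-X_R\|\le\delta$ for each $i$. Group these $x$ by the empirical laws $p_\beta$ of $(x_a)_{a\in\beta}$. There are $e^{o(n)}$ groups. A group contributes only if each $p_{\bar\beta}$ is the reversal of $p_\beta$.

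Take $x$ uniform in such a group, and let $\nu_v$ be the law of $x_v$. By subadditivity of entropy and Lemma~\ref{lem-count}, the logarithm of the group's contribution is at most
\begin{equation}\label{eq-group}
\sum_vH(\nu_v)-\frac12\sum_\beta|\beta|H(p_\beta)+o(n).
\end{equation}
Let $D_\beta\subset E_\beta$ be the far half of $E_\beta$, consisting of the walks that start with the given half-edge. The tree $B_v$ is the disjoint union of its root and the sets $D_{\beta(a)}$ for $a$ at $v$. Moreover, $p_\beta$ is the average of $\nu_v|_{E_a}$ over $a\in\beta$. The properties of $c$ therefore give
\[
\sum_vH(\nu_v)\le\sum_vc(\nu_v,o)+\sum_\beta|\beta|\sum_{y\in D_\beta}c(p_\beta,y).
\]
Reversal exchanges the two halves of $E_\beta$, so the last term equals $\frac12\sum_\beta|\beta|H(p_\beta)$. Thus \eqref{eq-group} is at most $\sum_vc(\nu_v,o)+o(n)$.

If $\nu_v^i$ is the law of $x_v^i$, then $c(\nu_v,o)\le\sum_ic(\nu^i_v,o)$. Finally, concavity gives $\sum_vc(\nu_v^i,o)\le n\,c(\langle\nu^i\rangle,o)\le nh_{R,\delta}(X)$.
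\end{proof}

\section{Proof of Proposition~\ref{prop-key}}\label{sec-prop}

Throughout this section the frames $\Omega_n$ support $X$. We write $h=h(X)$ and take $\delta\le1$.

Let $x=(x^1,\dots,x^k)$ be a tuple of labelings of radius $R$, and let $a$ be a uniform half-edge. Call $x$ \emph{$\delta$-admissible} if $\|\langle x^i\rangle-X_R\|\le\delta$ for each $i$ and
\begin{equation}\label{eq-indep}
\sum_{i=1}^kH(x_a^i\mid\beta(a))-H(x_a\mid\beta(a))\le\delta .
\end{equation}
Let $Z_{k,R,\delta}(G)$ count the $\delta$-admissible tuples that fit $G$. Thus $Z_{1,R,\delta}=Z_{R,\delta}$ and $Z_{k,R,\delta}\le(Z_{R,\delta})^k$.

The left side of \eqref{eq-indep} is a relative entropy with respect to a product of marginals. It does not increase if we discard coordinates or decrease $R$. In particular, $Z_{k,R,\delta}$ is nonincreasing in $R$. For a fixed tuple of colorings, changing $\eta n$ edges changes only $O_R(\eta n)$ of the $x_v$. Since entropy is uniformly continuous, there is $\eta_0=\eta_0(k,R,\delta)>0$ such that
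\begin{equation}\label{eq-stable}
Z_{k,R,\delta}(G')\ge Z_{k,R,\delta/2}(G)\quad\text{if }G,G'\in\Omega_n\text{ and }|G\setminus G'|\le\eta_0n .
\end{equation}

Consider random graphs $G\in\Omega_n$ with arbitrary laws. Call $G$ \emph{tame} if its law has density at most $e^{C_0n}$, for some constant $C_0$. Call $G$ \emph{rich} if, for all $k,R,\delta,\eps$, w.h.p.
\[
Z_{k,R,\delta}(G)\ge e^{n(kh-\eps)}.
\]
Call a random partial matching $F$ \emph{promising} if the same holds with $\EE[Z_{k,R,\delta}\mid F]$ on the left. Expectations always refer to the uniform measure on $\Omega_n$.

Let $G$ be tame, let $C_1=C_0+d$, and let $Y\ge0$ be a function on $\Omega_n$. Then w.h.p.
\begin{equation}\label{eq-markov}
e^{-C_1n}Y(G)\le\EE[Y\mid F]\le e^{C_1n}\EE Y\qquad\text{for all }F\subset G.
\end{equation}
Indeed, fix a set of half-edges, and let $F$ consist of the edges meeting it. For uniform $G$, each inequality fails with probability at most $e^{-C_1n}$, by Markov's inequality. Now multiply by $2^{dn}e^{C_0n}$.

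\begin{lem}\label{lem-start}
The empty matching is promising.
\end{lem}

\begin{proof}
Sample all the $x_v^i$ independently, with $x_v^i\sim\nu_v$. Let $p_\beta$ be the empirical law of $(x_a)_{a\in\beta}$. Its expected distance from its mean is $O(|\beta|^{-1/2})$, and $\sum_\beta|\beta|^{1/2}=o(n)$. By \eqref{eq-s1}, w.h.p.
\begin{equation}\label{eq-typical}
\sum_\beta|\beta|\,\|p_\beta-\pi_\beta^{\otimes k}\|=o(n),\qquad\|\langle x^i\rangle-X_R\|=o(1)\quad(i\le k).
\end{equation}
By Chebyshev's inequality, w.h.p.\ the sampled tuple has probability $\exp(-k\sum_vH(\nu_v)+o(n))$. Hence at least $\exp(k\sum_vH(\nu_v)-o(n))$ tuples satisfy \eqref{eq-typical}.

For each of them, all but $o(n)$ half-edges can be matched so that the labels fit. Complete this matching in $\Omega_n$, and let $x'$ be the tuple that fits the completed graph and has the same root colors as $x$. Then $x'$ differs from $x$ at $o(n)$ vertices. So $x'$ also satisfies \eqref{eq-typical}, and the map $x\mapsto x'$ is at most $e^{o(n)}$-to-one.

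For large $n$, each $x'$ is $\delta$-admissible. By Lemma~\ref{lem-count}, it fits with probability $\exp(-\frac k2\sum_\beta|\beta|H(\pi_\beta)+o(n))$. Now apply \eqref{eq-s2}.
\end{proof}

\begin{lem}\label{lem-delete}
If $G$ is tame and rich, then every random $F\subset G$ is promising.
\end{lem}

\begin{proof}
Split a $\delta$-admissible $jk$-tuple $x$ into $j$ consecutive $k$-tuples $x^{(1)},\dots,x^{(j)}$. Each is $\delta$-admissible. Let $\chi$ indicate that the uniform half-edge $a$ is not covered by $F$. By \eqref{eq-indep},
\[
\sum_{i=1}^jH(x_a^{(i)}\mid\beta(a),\chi)-H(x_a\mid\beta(a),\chi)\le\delta+\log2\le2 .
\]
The event $\chi=0$ contributes a nonnegative amount to the left side, so the contribution of $\chi=1$ is at most $2$. Lemma~\ref{lem-count} now gives
\[
\PP(x\text{ fits}\mid F)\le e^{dn+o(n)}\prod_{i=1}^j\PP(x^{(i)}\text{ fits}\mid F).
\]
Sum over $x$, and use richness and \eqref{eq-markov}. We find that w.h.p.
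\[
e^{n(jkh-1-C_1)}\le\EE[Z_{jk,R,\delta}\mid F]\le e^{dn+o(n)}\,\EE[Z_{k,R,\delta}\mid F]^j .
\]
Take $j$th roots. Since $C_1$ does not depend on $j$, and $j$ is arbitrary, $F$ is promising.
\end{proof}

\begin{lem}\label{lem-complete}
If $G$ is tame and $F\subset G$ is promising, then a uniform completion $G'$ of $F$ is tame and rich.
\end{lem}

\begin{proof}
A given partial matching is chosen as $F$ with probability at most $e^{C_0n}$ times the fraction of graphs that contain it. Each graph contains $2^{dn/2}$ partial matchings. Hence $G'$ has density at most $2^{dn/2}e^{C_0n}$.

Fix $k,R,\delta,\eps$, and let $u>0$ be small. Choose $R'\ge R$ and $\delta'\le\delta/2$ with $h_{R',\delta'}(X)\le h+u$. Put $Y=Z_{k,R',\delta'}$. By Jensen's inequality, \eqref{eq-markov}, and Lemma~\ref{lem-moment}, for a large fixed $j$ we have w.h.p.
\[
\EE[Y^2\mid F]\le\big(e^{C_1n}\EE Y^j\big)^{2/j}\le e^{2nk(h+2u)} .
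\]
Also, $\EE[Y\mid F]\ge2e^{nk(h-u)}$ w.h.p. For such $F$, the Paley--Zygmund inequality gives
\[
\PP\big(Y\ge e^{nk(h-u)}\mid F\big)\ge e^{-6kun}.
\]
Apply \eqref{eq-azuma}, with $K=2$, to the number of edges that must be changed to reach this event. It shows that w.h.p.\ $G'$ is within $3\sqrt{6dku}\,n$ edges of the event. Choose $u$ with $3\sqrt{6dku}\le\eta_0(k,R,\delta)$ and $ku\le\eps$. Since $Y\le Z_{k,R,\delta/2}$, the claim follows from \eqref{eq-stable}.
\end{proof}

We now steer a rich graph toward an arbitrary event of exponentially small probability.

\begin{proof}[Proof of Proposition~\ref{prop-key}]
Let $\cA=\{Z_{R,\delta}<e^{n(h-\eps)}\}$, and suppose that $\PP(\cA)\ge e^{-Cn}$ along a subsequence. Put
\[
\eta=\min\{1,\eta_0(1,R,\delta)\}/(d+1),\qquad\Lambda=e^{(C+d)/\eta}.
\]
We grow partial matchings $F\subset K$, both initially empty, and keep $\PP(\cA\mid K)>0$. For an edge $e$ that can be added to $K$, define its \emph{ratio} to be $\PP(\cA\mid K+e)/\PP(\cA\mid K)$. The ratios of the possible edges at any uncovered half-edge average to $1$. Call a block $\beta$ \emph{live} if $|\beta|\ge4/\eta$ and at least $\eta|\beta|$ of its half-edges are not covered by $K$.

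A \emph{round} begins by sampling a fresh uniform completion $G$ of $F$, with no half-edges exposed. It then repeats the following steps.
\begin{enumerate}
\item While some edge has ratio at least $\Lambda$, add such an edge to $K$, but not to $F$. Call it \emph{forced}.
\item Choose a live block $\beta$ with fewer than $\eta|\beta|/(8\Lambda)$ exposed half-edges. If there is none, end the round.
\item Choose an unexposed $a\in\beta$ not covered by $K$. Expose $a$ and its partner $b$ in $G$. If $b$ is not covered by $K$ and $ab$ has ratio at least $\frac12$, add $ab$ to both $F$ and $K$. Call this a \emph{success}.
\end{enumerate}
If $m$ edges have been forced in total, then $1\ge\PP(\cA\mid K)\ge e^{-Cn}\Lambda^m2^{-dn/2}$. Hence $m\le\eta n$.

In step (3) there are at least $\eta|\beta|-1\ge\frac34\eta|\beta|$ possible edges at $a$. Their ratios are less than $\Lambda$ and average to $1$. So at least $3\eta|\beta|/(8\Lambda)$ of them have ratio at least $\frac12$. The blocks $\beta$ and $\bar\beta$ have equally many exposed half-edges, so at least $\eta|\beta|/(4\Lambda)$ of these edges end at an unexposed half-edge. Given the past, $b$ is uniform among the unexposed half-edges of $\bar\beta\setminus\{a\}$ not covered by $F$. Thus step (3) succeeds with conditional probability at least $\eta/(4\Lambda)$.

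Suppose that the live blocks have total size at least $\eta n$ when a round ends. Then step (3) was performed at least $\eta^2n/(16\Lambda)$ times in that round. Outside an event of probability $o(1)$, the round therefore had at least $\eta^3n/(128\Lambda^2)$ successes. There can be at most $dn/2$ successes in all, and a block that is not live never becomes live. So after a number of rounds that does not depend on $n$, w.h.p.\ the live blocks have total size less than $\eta n$.

Blocks of size less than $4/\eta$ contain $o(n)$ half-edges. Hence $K$ now leaves at most $(d+1)\eta n+o(n)$ half-edges uncovered. Since $\PP(\cA\mid K)>0$, some $G^*\in\cA$ contains $K$. Let $G$ be a final uniform completion of $F$. Then w.h.p.\ $|G^*\setminus G|\le(d+1)\eta n$.

The graph of the first round is tame and rich, by Lemmas~\ref{lem-start} and~\ref{lem-complete}. By Lemmas~\ref{lem-delete} and~\ref{lem-complete}, so is each of the boundedly many later graphs, including $G$. Now \eqref{eq-stable} gives $Z_{R,\delta}(G^*)\ge e^{n(h-\eps)}$ w.h.p., contradicting $G^*\in\cA$.
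\end{proof}

\section{Proof of Theorem~\ref{thm-main}}

If $f_R(X)\ge h(X)$ for all $R$, then the marginals of $X$ satisfy \eqref{eq-s1} and \eqref{eq-s2} in every sequence of frames. We will find a nearly optimal process with this property. To do so, we use Proposition~\ref{prop-key} to show that one model forces the existence of about $e^{nh(X)}$ others, and compare with the first moment.

Until the final proof, $G$ is sampled from $\GG_{n,d}$ and $\gamma$ is uniform. Define $\varphi_*=\limsup_n\EE\Phi(G,\gamma)$. Let $U$ be the component of $w$ when the edge $ow$ is removed from $T$, and put $I(X)=I(X_U;X_{U^c})$.

Say that $(X,s)$ is \emph{attained} if the following holds along a subsequence. There are events $\cA_n$ of probability $e^{-o(n)}$, and each $(G,\gamma)\in\cA_n$ has a nonempty set of at least $e^{ns-o(n)}$ colorings, for which $L(G,\gamma,\sigma)\to X$ uniformly.

We may always assume that the graphs in such events are locally tree-like. Indeed, the number of vertices whose $R$-ball contains a cycle has bounded mean, so by \eqref{eq-azuma} it exceeds $\eps n$ with exponentially small probability.

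\begin{lem}\label{lem-attain}
For every $\eps>0$, some attained pair $(X,s)$ satisfies $s+\varphi(X)\ge\varphi_*-\eps$ and $I(X)<\infty$.
\end{lem}

\begin{proof}
Along a subsequence, $\Phi\ge\varphi_*-o(1)$ w.h.p. If $R_n\to\infty$ slowly, then $\bar L_{R_n}$ takes $e^{o(n)}$ values, and determines $\varphi(\bar L)$ up to $o(1)$. By pigeonholing and compactness, there is a pair $(X^0,s)$ with $s+\varphi(X^0)=\varphi_*$ that is attained with $\bar L$ in place of $L$. Let $\cA_n$ be the corresponding events.

Fix $\rho\in(0,1)$. Delete each edge of $T$ independently with probability $\rho$, and color the clusters by restrictions of independent copies of $X^0$. Call the resulting process $X$. As $\rho\to0$ it converges to $X^0$, so we may assume $s+\varphi(X)\ge\varphi_*-\eps$.

Now delete each edge of $G$ with probability $\rho$. Rematch the freed half-edges uniformly, and resample their twists. This preserves the law of $(G,\gamma)$. Fix a starting point in $\cA_n$ and one of its colorings, and explore the new graph to bounded depth from a uniform vertex. Each new edge leads to an almost uniform freed half-edge. Because its twist is fresh, the cluster found there is asymptotically colored by an independent copy of $X^0$. Explorations from two uniform vertices are asymptotically independent. Hence $\bar L\to X$ in probability, uniformly in the starting data.

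Next, choose independent uniform $g_v\in\Gamma$. Replace $\sigma_v$ by $g_v\sigma_v$, and $\gamma_a$ by $\gamma_ag_v^{-1}$ for $a$ at $v$. This also preserves the law of $(G,\gamma)$, and it multiplies the coloring seen from $v$ by $g_v$. So now $L\to X$ in probability. By Markov's inequality, w.h.p.\ this holds for at least half of the given colorings. Thus $(X,s)$ is attained.

It remains to bound $I(X)$. Fix $R$. For a coloring $\sigma$ and a freed half-edge $a$, take the cluster of retained edges seen from the vertex of $a$, to depth $R$. Apply the original $\gamma_a$ to its colors, and label $a$ by the isomorphism class of the result. Given $\gamma$ and the retained edges, the $m$ deleted edges form a uniform matching.

Let $P$ be the empirical law of the ordered pairs of labels on the deleted edges, and let $I(P)$ be its mutual information. By Stirling's formula, a given $P$ occurs with probability at most $e^{-mI(P)+O(\log n)}$. So with probability at least $1-e^{-n+o(n)}$, every $\sigma$ satisfies $mI(P)\le n(1+\log q)$. Averaging $P$ under $\Gamma$ increases $I(P)$ by at most $\log|\Gamma|$.

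On $\cA_n$, w.h.p.\ $m\sim\rho dn/2$, and for a given coloring from our set the averaged $P$ converges. Its limit is the law of the classes of the two depth-$R$ clusters at $o$ and $w$ in $T-ow$, colored by a single copy of $X^0$. Since $\PP(\cA_n)=e^{-o(n)}$, these classes have mutual information at most
\[
2(1+\log q)/(\rho d)+\log|\Gamma| .
\]
Given their classes, the two colored clusters are independent and uniform, so they obey the same bound. Under $X$, their joint law is a mixture of this law and the product of its marginals, and the rest of each side is then sampled independently. Convexity and data processing give the same bound for the two sides of $X$ to depth $R$. Let $R\to\infty$.
\end{proof}

Let $P_t$ be the restriction of $X$ to $\{z<t\}$, and define the \emph{remote past}
\[
\cT=\bigcap_{t}\sigma(\xi,P_t).
\]
Moving the root shifts all heights by a bounded function of $\xi$. Hence $\cT$ is invariant under $\mathrm{Aut}(T)\times\Gamma$.

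\begin{lem}\label{lem-tail}
If $I(X)<\infty$, then for every $R$,
\[
H(X_{B_R}\mid\cT)-\tfrac d2H(X_{E_R}\mid\cT)\ge h(X).
\]
\end{lem}

\begin{proof}
All entropies and informations below are conditional on $\xi$. Fix $u>0$. Let $S_t$ be the restriction of $X$ to $\{t\le z<t+u\}$, and let $S_t^V$ be its part in a set $V$. For finite $D$, the function $H(X_D\mid P_t)$ decreases from $H(X_D\mid\cT)$ to $0$. Therefore
\begin{equation}\label{eq-slab}
\int_{-\infty}^\infty I(X_D;S_t\mid P_t)\,dt=uH(X_D\mid\cT).
\end{equation}

We first claim that, for every finite $D$,
\begin{equation}\label{eq-diag}
\int_{-\infty}^\infty I(S_t^U;S_t^{U^c}\mid P_t,X_D)\,dt\le u^2I(X).
\end{equation}
Fix $\xi$ off the edge $ow$. Let $N(s,t)$ be the mutual information between the restrictions of $X$ to
\[
U\cap(D\cup\{z-z(w)<s\})\qquad\text{and}\qquad U^c\cap(D\cup\{z<t\}).
\]
This function is nondecreasing in each variable and takes values in $[0,I(X)]$. Put
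\[
\Delta(s,t)=N(s+u,t+u)-N(s,t+u)-N(s+u,t)+N(s,t).
\]
By the chain rule, $\Delta$ is a conditional mutual information, so $\Delta\ge0$. Telescoping gives $\iint\Delta\le u^2I(X)$. Given $\xi$, the integrand in \eqref{eq-diag} is $\Delta(t-z(w),t)$. Since $z(w)$ is independent of the labels we fixed and has density at most $1$, the claim follows.

Let $A=\int I(X_{E_R};S_t^U\mid P_t)\,dt$, which is finite by \eqref{eq-slab}. Replacing $U$ by $U^c$ does not change $A$: flip the edge, and shift $t$ for each fixed $\xi$. The chain rule gives
\begin{align*}
I(X_{E_R};S_t\mid P_t)\le{}&I(X_{E_R};S_t^U\mid P_t)+I(X_{E_R};S_t^{U^c}\mid P_t)\\
&+I(S_t^U;S_t^{U^c}\mid P_t,X_{E_R}).
\end{align*}
Integrating, we obtain
\begin{equation}\label{eq-edge}
uH(X_{E_R}\mid\cT)\le2A+u^2I(X).
\end{equation}

Let $U_1,\dots,U_d$ be the branches at $o$, and let $E^i\subset B_R$ be the corresponding copies of $E_R$. Reveal $S_t$ at $o$, and then in each branch in turn. Since $I(V;W\mid W')\ge I(V;W)-I(W;W')$ for any random variables, we get
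\begin{align*}
I(X_{B_R};S_t\mid P_t)\ge{}&H(S_t^{\{o\}}\mid P_t)\\
&+\sum_{i=1}^d\Big(I(X_{E^i};S_t^{U_i}\mid P_t)-I(S_t^{U_i};S_t^{U_i^c}\mid P_t)\Big).
\end{align*}
For $-u<t\le0$, the first term is at least $h(X)$. Integrating gives
\[
uH(X_{B_R}\mid\cT)\ge uh(X)+dA-du^2I(X).
\]
Subtract $d/2$ times \eqref{eq-edge}, divide by $u$, and let $u\to0$.
\end{proof}

The next lemma is the first moment bound of \cite{Bow,BC}, with twists included.

\begin{lem}\label{lem-first}
For every process $X$ and every $R$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\EE Z_{R,\delta}\le f_R(X).
\]
\end{lem}

\begin{proof}
At each vertex $v$, record its color and the ordered list of isomorphism classes of the $d$ colored branches of its $R$-ball in the tree of walks. Call this record $A_v$, and let $g_v\in\Gamma^d$ be the twists at $v$. For $a=(v,i)$, the pair $(A_v,i)$ determines the ordered pair $\ell_a$ of classes of the two halves of the copy of $E_R$ around $a$. On an edge $ab$, the pairs $\gamma_a\ell_a$ and $\gamma_b\ell_b$ are reverses of each other.

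There are polynomially many empirical laws of $(A_v,g_v)$. Let $(A,g)$ have such a law, arising from some model. Let $i$ be uniform in $[d]$, let $\ell$ be the pair determined by $(A,i)$, and put $\ell'=g_i\ell$. By Lemma~\ref{lem-count}, this law contributes to $\EE Z_{R,\delta}$ with exponent at most
\[
H(A,g)-d\log|\Gamma|-\tfrac d2H(\ell').
\]
Let $\tilde A$ be $A$ symmetrized under $\Gamma$ and under permutations of the branches. Let $\tilde\ell$ be $\ell$ symmetrized under $\Gamma$. Then $H(A)\le H(\tilde A)$, and by data processing,
\[
d\log|\Gamma|-H(g\mid A)\ge d\big(\log|\Gamma|-H(g_i\mid A,i)\big)\ge d\,\mathrm{KL}(\ell'\|\tilde\ell).
\]
Moreover, $\mathrm{KL}(\ell'\|\tilde\ell)=H(\tilde\ell)-H(\ell')\ge0$. So the exponent is at most $H(\tilde A)-\frac d2H(\tilde\ell)$.

This quantity equals $f_R(\bar L)$. Indeed, given their classes, the branches are independent and uniform, and their conditional entropies cancel in $f_R$. Since $\|\bar L_R-X_R\|\le\delta$, the lemma follows by continuity.
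\end{proof}

\begin{prop}\label{prop-entropy}
If $(X,s)$ is attained and $I(X)<\infty$, then $s\le h(X)\le f_R(X)$ for every $R$.
\end{prop}

\begin{proof}
We work along the given subsequence. There $\EE Z_{R,\delta}\ge e^{ns-o(n)}$. Averaging Lemma~\ref{lem-moment} over twists and frames gives $s\le h_{R,\delta}(X)$, and hence $s\le h(X)$.

For the second inequality, give the half-edges of $G$ independent uniform labels $\xi_a$. For a coloring $\sigma$, mark each vertex with its twists, its color, and the first $r$ binary digits of its labels. On $T$, let $Y^r$ consist of $X_{B_r}$ and the first $r$ digits of $\xi$ on the edges of $B_r$.

Call a frame of depth $r=r_n$ with these marks \emph{good} if the colors and digits seen within distance $r$ of a uniform vertex have a law within $\eps_n$ of that of $Y^r$. This is a property of the frame alone. Let $r_n\to\infty$ and $\eps_n\to0$ slowly enough. Then the frames have $o(n)$ blocks. Moreover, since $(X,s)$ is attained on locally tree-like graphs, the law of large numbers for $\xi$ gives
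\begin{equation}\label{eq-good}
\PP(\text{for some }\sigma\text{, the frame of }G\text{ is good})\ge e^{-o(n)}.
\end{equation}

We claim that every sequence of good frames supports $X$. Fix $R$. Let $\nu^*$ and $\pi^*$ be the conditional laws of $X_{B_R}$ and $X_{E_R}$ given $\cT$. Put
\[
\nu^r=\EE[\nu^*\mid Y^r],\qquad\pi^r=\EE\big[\pi^*\ \big|\ Y^r|_{E_r}\big],
\]
and use uniform laws at values of probability zero. These functions are equivariant under $\Gamma$ and under the automorphisms of $B_r$ and $E_r$, respectively. Evaluating them on the colors and digits seen from each vertex and half-edge therefore defines laws $\nu_v$ and $\pi_\beta$, with $\pi_{\bar\beta}$ the reversal of $\pi_\beta$.

By martingale convergence, $\nu^r\to\nu^*$ and $\pi^r\to\pi^*$ in $L^1$. Since $\nu^*|_{E_R}=\pi^*$ and $\EE\nu^*=X_R$, goodness implies \eqref{eq-s1}. It also shows that the left side of \eqref{eq-s2}, divided by $n$, tends to $H(X_{B_R}\mid\cT)-\frac d2H(X_{E_R}\mid\cT)$. Lemma~\ref{lem-tail} now gives \eqref{eq-s2}, proving the claim.

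Fix $R,\delta,\eps$, and apply Proposition~\ref{prop-key} to the worst good frame for each $n$. For large $n$, in every good frame,
\[
\PP\big(Z_{R,\delta}<e^{n(h(X)-\eps)}\big)\le(eq)^{-n}.
\]
For fixed $(\gamma,\xi,\sigma)$, the frames partition the set of graphs. A union bound over the $q^n$ colorings, together with \eqref{eq-good}, gives
\[
\PP\big(Z_{R,\delta}\ge e^{n(h(X)-\eps)}\big)\ge e^{-o(n)}-e^{-n}.
\]
By Lemma~\ref{lem-first}, $f_R(X)\ge h(X)-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Fix $\eps>0$. By Lemma~\ref{lem-attain} and Proposition~\ref{prop-entropy}, there is a process $X$ such that
\[
h(X)+\varphi(X)\ge\varphi_*-\eps/4,\qquad f_R(X)\ge h(X)\quad\text{for all }R.
\]
Choose $R$ and $\delta\le\eps$ so that every $(R,\delta)$-model of $X$ has $\varphi(\bar L)\ge\varphi(X)-\eps/4$. The color frequencies of these models are within $\eps$ of the law of $X_o$, which is $\Gamma$-invariant. Thus
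\begin{equation}\label{eq-last}
Z_{R,\delta}\ge e^{n(h(X)-\eps/4)}
\end{equation}
implies $\Phi>\varphi_*-\eps$, even for the restricted sum.

Suppose that (2) fails for some $C$. Then it fails along a sequence of block models with $o(n)$ blocks and $n\to\infty$. For each twist $\gamma$, partition these models into frames, using only $\gamma$ for the marks. Let the depth tend to infinity so slowly that the frames still have $o(n)$ blocks.

Every sequence of these frames supports $X$, with $\nu_v$ and $\pi_\beta$ the marginals of $X$. By Proposition~\ref{prop-key}, for large $n$ the bound \eqref{eq-last} fails with probability at most $e^{-Cn}|\Gamma|^{-dn}$, uniformly over twists and frames. Averaging over frames and summing over the $|\Gamma|^{dn}$ twists gives a contradiction. This proves (2).

Finally, (2) for the model with one block gives $\liminf_n\EE\Phi(\GG_{n,d},\gamma)\ge\varphi_*$. Since $\varphi_*$ was defined as the upper limit, the means converge. Exponential concentration and the Borel--Cantelli lemma give (1).
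\end{proof}

\begin{thebibliography}{99}

\bibitem{ALWZ}
R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang.
Improved bounds for the sunflower lemma.
{\em Annals of Mathematics}, 194, 2021.

\bibitem{ALM}
A.~Amit, N.~Linial, and J.~Matou\v sek.
Random lifts of graphs: independence and chromatic number.
{\em Random Structures \& Algorithms}, 20, 2002.

\bibitem{AL}
P.~M. Aronow and P.~Lopatto.
Maximum cut and maximum bisection in random regular graphs.
arXiv:2609.19057.

\bibitem{AP}
T.~Austin and M.~Podder.
Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees.
{\em Journal of Statistical Physics}, 170, 2018.

\bibitem{BBS}
\'A.~Backhausz, C.~Bordenave, and B.~Szegedy.
Typicality and entropy of processes on infinite trees.
{\em Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques}, 58, 2022.

\bibitem{BGT}
M.~Bayati, D.~Gamarnik, and P.~Tetali.
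Combinatorial approach to the interpolation method and scaling limits in sparse random graphs.
{\em The Annals of Probability}, 41, 2013.

\bibitem{BC}
C.~Bordenave and P.~Caputo.
Large deviations of empirical neighborhood distribution in sparse random graphs.
{\em Probability Theory and Related Fields}, 163, 2015.

\bibitem{Bow}
L.~Bowen.
The ergodic theory of free group actions: entropy and the $f$-invariant.
{\em Groups, Geometry, and Dynamics}, 4, 2010.

\bibitem{CZ}
M.~Castellana and L.~Zdeborov\'a.
Adversarial satisfiability problem.
arXiv:1011.1273.

\bibitem{CH}
E.~Cs\'oka and V.~Harangi.
The independence ratio of random regular graphs and the limits of factors of iid.
arXiv:2612.51040.

\bibitem{DMS}
A.~Dembo, A.~Montanari, and S.~Sen.
Extremal cuts of sparse random graphs.
{\em The Annals of Probability}, 45, 2017.

\bibitem{Gam}
D.~Gamarnik.
Right-convergence of sparse random graphs.
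{\em Probability Theory and Related Fields}, 160, 2014.

\bibitem{GT}
F.~Guerra and F.~Toninelli.
The thermodynamic limit in mean field spin glass models.
{\em Communications in Mathematical Physics}, 230, 2002.

\bibitem{HLS}
H.~Hatami, L.~Lov\'asz, and B.~Szegedy.
Limits of locally-globally convergent graph sequences.
{\em Geometric and Functional Analysis}, 24, 2014.

\bibitem{Hua}
B.~Huang.
Convergence of maximum bisection ratio of sparse random graphs.
{\em Electronic Communications in Probability}, 23, 2018.

\bibitem{Kie}
J.~Kieffer.
A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space.
{\em The Annals of Probability}, 3, 1975.

\bibitem{KRU}
S.~Kudekar, T.~Richardson, and R.~Urbanke.
Threshold saturation via spatial coupling: why convolutional LDPC ensembles perform so well over the BEC.
{\em IEEE Transactions on Information Theory}, 57, 2011.

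\bibitem{PR}
G.~Parisi and T.~Rizzo.
Large deviations of the free-energy in diluted mean-field spin-glass.
arXiv:0910.4553.

\bibitem{RV}
M.~Rahman and B.~Vir\'ag.
Local algorithms for independent sets are half-optimal.
{\em The Annals of Probability}, 45, 2017.

\bibitem{Sal}
J.~Salez.
The interpolation method for random graphs with prescribed degrees.
{\em Combinatorics, Probability and Computing}, 25, 2016.

\bibitem{Shr}
C.~Shriver.
The relative $f$-invariant and non-uniform random sofic approximations.
arXiv:2003.00663.

\bibitem{Tal}
M.~Talagrand.
Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis.
{\em Journal of Statistical Physics}, 126, 2007.

\bibitem{Wor}
N.~Wormald.
Models of random regular graphs.
In {\em Surveys in Combinatorics}. Cambridge University Press, 1999.

\bibitem{ZB}
L.~Zdeborov\'a and S.~Boettcher.
A conjecture on the maximum cut and bisection width in random regular graphs.
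{\em Journal of Statistical Mechanics}, P02020, 2010.

\end{thebibliography}

\end{document}
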